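\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\GTwo}{\mathrm G_2}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Mon}{\operatorname{Mon}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
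\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ddb}{\mathrm i\partial\bar\partial}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\abc}{\alpha\beta\gamma}

\title{Arithmetic Monodromy with Applications to $\GTwo$-Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to finite index, the monodromy group of Joyce's first closed manifold with holonomy $\GTwo$. Deformations of its torsion-free $\GTwo$-structure realise a subgroup of finite index in the automorphism group of its cohomology ring, and this subgroup is commensurable with $\SL_{40}(\Z)\ltimes\Z^{120}$. The required loops come from families of K3 surfaces and of real Calabi--Yau threefolds.

As applications, we show that the corresponding component of the $\GTwo$-moduli space has infinite-dimensional rational homology, and we find its image under the period map up to rational rays.
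\end{abstract}

\maketitle

\section{Introduction}

A $\GTwo$-structure on a seven-manifold $M$ is a three-form $\varphi$ whose stabiliser at each point is the compact group $\GTwo$. It determines a metric and an orientation, hence a four-form $\Theta(\varphi)=*_\varphi\varphi$, and it is \emph{torsion-free} if both forms are closed. On a closed, simply connected manifold, the metric then has holonomy $\GTwo$. Joyce \cite{JoyceI} constructed the first closed examples. He also showed that the \emph{moduli space} $\cM(M)$ of torsion-free $\GTwo$-structures modulo $\Diff(M)_0$ is a manifold, on which the \emph{period map} $\varphi\mapsto[\varphi]\in H^3(M;\R)$ is a local diffeomorphism.

Much less is known globally. The moduli space can be disconnected even after dividing by all diffeomorphisms \cite{CGN}. Crowley, Goette and Hertl \cite{CGH} showed that the component containing Joyce's first example has non-trivial $\pi_2$, and Hertl \cite{Hertl} showed that this group contains $\Z^{12}$. These spheres stay close to the flat orbifold from which the manifold is built.

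In this article we use families that travel far from the flat orbifold. Let $\cM(M)_\varphi$ be the component of $\varphi$, and let $\Mod(M,\varphi)\subseteq\pi_0\Diff(M)$ be its stabiliser. The \emph{monodromy group}
\[
\Mon(M,\varphi)\subseteq\Aut\bigl(H^*(M;\Z)\bigr)
\]
is the image of $\Mod(M,\varphi)$ in the group of graded ring automorphisms. For K3 surfaces, the analogous group has finite index \cite{Borcea}, as a consequence of the global description of their moduli space. No such description is available for holonomy $\GTwo$. The closest result that we know of is due to Thakar \cite{Thakar}, who obtained infinite monodromy for another of Joyce's manifolds from the action of $\SL_3(\Z)$ on its flat orbifold. Our main result is the analogue of the K3 theorem.

\begin{thmx}\label{A}
Let $(M,\varphi)$ be Joyce's first example \cite{JoyceI}, which is simply connected with $b^2=12$ and $b^3=43$. Then $\Mon(M,\varphi)$ has finite index in $\Aut(H^*(M;\Z))$. Both groups are commensurable with $\SL_{40}(\Z)\ltimes\Hom(\Z^3,\Z^{40})$.
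\end{thmx}

A group of this size cannot act properly on a $43$-dimensional manifold of finite topological type. This leads to our main application.

\begin{thmx}\label{B}
For Joyce's first example,
\[
\dim_\Q H_*\bigl(\cM(M)_\varphi;\Q\bigr)=\infty .
\]
In particular, $\cM(M)_\varphi$ is not homotopy equivalent to a finite complex. Either its fundamental group is infinite, or one of its higher homotopy groups has infinite rank.
\end{thmx}

The proof does not identify the degree in which the homology is infinite.

Theorem \ref{A} also tells us which periods occur within a single deformation family. The period of any torsion-free $\GTwo$-structure inducing the given orientation lies in the cone
\[
\mathcal C=\{u\in H^3(M;\R)\,:\,\langle u\cup a\cup a,[M]\rangle<0\text{ for all }0\ne a\in H^2(M;\R)\},
\]
see \cite[Section 10.2]{JoyceBook}. It turns out that there is no further inequality.

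\begin{corx}\label{C}
For Joyce's first example, every class in $\mathcal C$ that is not a multiple of a rational class is the period of a point of $\cM(M)_\varphi$.
\end{corx}

\begin{corx}\label{D}
For Joyce's first example and any non-zero $c\in H_4(M;\R)$, there is a $\varphi'\in\cM(M)_\varphi$ with $\langle\Theta(\varphi'),c\rangle<0$. If $c\in H_3(M;\R)$ is not a non-negative combination of the classes of the singular tori of the orbifold, there is a $\varphi'\in\cM(M)_\varphi$ with $\langle\varphi',c\rangle<0$.
\end{corx}

Thus no homology class has a coassociative representative for all deformations of $\varphi$. Likewise, any deformation-invariant count of associatives must vanish outside a three-dimensional cone in $H_3(M;\R)\cong\R^{43}$.

We sketch the proof of Theorem \ref{A}. Joyce's orbifold has three types of singular tori. Resolving one type gives a quotient of $T^3\times\mathrm{K3}$. Resolving two types gives a quotient of $S^1\times Y$, where $Y$ is one of Schoen's Calabi--Yau threefolds \cite{Schoen}. We move the K3 surface or the threefold around a loop and resolve the remaining tori fibrewise, using the construction of Joyce and Karigiannis \cite{JK}. The K3 loops, together with their commutators, give a full lattice of transvections in the direction of one particular class. Loops around nodal threefolds show that the orbit of this class spans a $40$-dimensional space. Together they give powers of all the elementary matrices that we need.

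Several ingredients have precedents. Both kinds of quotient are discussed in \cite[Section 7]{JK}, and the orbifold limit of Schoen's threefold is well known, see for example \cite{BSN}. Kovalev and Nordstr\"om \cite{KN} showed that two different gluing constructions of this manifold lead to the same component; Lemma \ref{stages} is a statement of the same kind. Deriving information on periods from dense orbits of an arithmetic group follows Verbitsky's work on hyperk\"ahler manifolds \cite{Verbitsky}.

\vspace{10pt}
\noindent\textbf{Outline of the article:}
Section \ref{S2} collects the gluing theory and describes Joyce's example. Section \ref{S3} gives algebraic models for the partial resolutions and controls their Ricci-flat metrics. In Section \ref{S4} we compute the monodromy of the two kinds of families and prove Theorem \ref{A}. The remaining results are derived in Section \ref{S5}, which uses Theorem \ref{A} only through its precise form, Theorem \ref{precise}.

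\section{Preliminaries on Orbifold Resolutions}\label{S2}

\subsection{Gluing in families}

Consider a closed $\GTwo$-structure $\varphi$ and a closed four-form $\psi$ on a closed seven-manifold, and put $\chi=\Theta(\varphi)-\psi$. We call the pair $(\varphi,\psi)$ \emph{$K$-admissible at scale $t$} if
\begin{gather*}
\|\chi\|_{C^0}\le Kt^{1/18},\qquad \|\chi\|_{L^2}\le Kt^{7/2+1/18},\qquad \|d\chi\|_{L^{14}}\le Kt^{-1/2+1/18},\\
\operatorname{inj}(g_\varphi)\ge t/K,\qquad |\mathrm{Rm}(g_\varphi)|\le Kt^{-2}.
\end{gather*}

\begin{theorem}[Joyce]\label{joyce}
For each $K$ there is a $t(K)>0$ such that a $K$-admissible pair $(\varphi,\psi)$ at a scale $t\le t(K)$ determines a torsion-free $\GTwo$-structure in the class $[\varphi]$. The assignment is natural under diffeomorphisms and takes paths of such pairs to paths.
\end{theorem}

This is \cite[Theorem 11.6.1]{JoyceBook}, in the form given in \cite[Section 2.3]{JK}. The solution is the limit of an iteration that involves only $(\varphi,\psi)$ and converges uniformly, which gives the second sentence. The argument for families is carried out in \cite[Theorem 6.2]{CGH} with the exponent $1/2$ in place of $1/18$; the value of the exponent plays no role in it.

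Let $(O,\varphi)$ be a closed torsion-free $\GTwo$-orbifold whose singular set is a three-manifold $L$ with transverse singularity $\R^4/\pm1$. A nowhere vanishing harmonic one-form $\lambda$ on $L$ defines a complex structure on the normal bundle. Blowing up fibrewise gives a resolution $\hat O\to O$, with
\begin{equation}\label{split}
H^3(\hat O;\Q)=H^3(O;\Q)\oplus H^1(L;\Q).
\end{equation}
The first summand is pulled back. The second consists of products with the Thom class of the exceptional set.

\begin{theorem}[{Joyce--Karigiannis \cite[Theorem 1.1 and Section 6]{JK}}]\label{jk}
For small $t$ there is a pair $(\varphi_t,\psi_t)$ on $\hat O$ that is $K$-admissible at scale $t$, with $K$ independent of $t$. It equals $(\varphi,\Theta(\varphi))$ outside a neighbourhood of $L$ that shrinks to $L$ as $t\to0$.
\end{theorem}

\begin{rem}\label{jkrem}
We also use three features of the construction in \cite[Sections 3--6]{JK} that are not part of its statement. The pair is assembled from the normal exponential map, derivatives of $\varphi$ and $\lambda$, radial primitives, fixed cut-off functions, and solutions of a linear equation on a fixed Eguchi--Hanson space, for which we fix an equivariant right inverse. Consequently:
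\begin{itemize}
\item[(a)] The construction is natural and involves only the data on a neighbourhood $U$ of $L$.
\item[(b)] It is continuous in $(\varphi|_U,\lambda)$ for the smooth topology. The estimates over $U$ and the permitted range of $t$ are uniform on compact sets of data.
\item[(c)] If $\varphi|_U$ is flat and $\lambda$ is parallel, all correction terms vanish. One obtains the product of $L$ with an Eguchi--Hanson space of size $t$, cut off at a radius tending to zero.
\end{itemize}
In case (c), increasing the cut-off radius to a fixed size only decreases the error. This gives a path of admissible pairs ending at Joyce's original pair \cite{JoyceI}, which we call the \emph{Kummer pair}. Its error is $O(t^4)$ with all derivatives and is supported on a fixed annulus.
\end{rem}

\begin{definition}
We call $(O,\varphi)$ \emph{resolvable} if every component of $L$ is a three-torus on which all non-zero harmonic one-forms are nowhere vanishing.
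\end{definition}

This is an open condition on the metric of $L$. It holds if each component is finitely covered by a Riemannian product of a two-torus and a circle, because non-zero holomorphic one-forms on an elliptic curve have no zeros.

For a resolvable orbifold, the possible forms $\lambda$ make up a product of copies of $\R^3\setminus\{0\}$, which is simply connected. Theorems \ref{joyce} and \ref{jk} therefore single out a component of $\cM(\hat O)$, which we call the component \emph{determined by} $(O,\varphi)$.

\begin{prop}\label{loops}
Let $(O,\varphi_b)$, $b\in[0,1]$, be a path of resolvable orbifolds with $\varphi_1=f^*\varphi_0$ for a diffeomorphism $f$ of $O$. Then the monodromy group of the component determined by $(O,\varphi_0)$ contains an element that preserves the splitting \eqref{split} and acts as $f^*$ on the first summand.
\end{prop}

\begin{proof}
Choose a path of nowhere vanishing harmonic forms $\lambda_b$ with $\lambda_1=f^*\lambda_0$. The resolutions form a bundle over $[0,1]$. For one small $t$, the results above give a continuous family of torsion-free structures on its fibres. By naturality, $f$ lifts to an isomorphism between the two end fibres. Both this lift and parallel transport respect \eqref{split}.
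\end{proof}

\subsection{Joyce's first example}

On $T^7=\R^7/\Z^7$, the form
\[
\varphi_0=dx_{127}+dx_{136}+dx_{145}+dx_{235}-dx_{246}+dx_{347}+dx_{567}
\]
is preserved by the group $\Gamma\cong\Z_2^3$ with generators
\begin{align*}
\alpha(x)&=(-x_1,-x_2,-x_3,-x_4,x_5,x_6,x_7),\\
\beta(x)&=(-x_1,\tfrac12-x_2,x_3,x_4,-x_5,-x_6,x_7),\\
\gamma(x)&=(\tfrac12-x_1,x_2,\tfrac12-x_3,x_4,-x_5,x_6,-x_7).
\end{align*}
For $1\ne g\in\Gamma$, let $\ell_g$ be the set of indices $i$ with $g^*dx_i=dx_i$. The following table lists these sets, together with the indices in $\ell_g$ along which $g$ translates by $\frac12$.
\begin{equation}\label{table}
\begin{array}{c|ccccccc}
g&\alpha&\beta&\gamma&\alpha\beta&\alpha\gamma&\beta\gamma&\abc\\\hline
\ell_g&567&347&246&127&136&145&235\\
\text{translation}&-&-&-&2&1,3&1&2,3
\end{array}
\end{equation}
Throughout, $(\rho,\sigma,\tau)$ denotes an ordering of $\alpha,\beta,\gamma$. Given such an ordering, we name the three elements of $\ell_\rho$ by
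\[
\{k\}=\ell_\rho\cap\ell_\sigma,\qquad \{j\}=\ell_\rho\cap\ell_\tau,\qquad \{e\}=\ell_\rho\cap\ell_{\abc}.
\]
The element $\rho$ fixes sixteen three-tori, which $\Gamma/\langle\rho\rangle$ permutes freely \cite{JoyceI}. They give four singular tori of $T^7/\Gamma$, said to be of \emph{type} $\rho$. The flat orbifold is resolvable. Its resolution is $M$, and the component it determines is $\cM(M)_\varphi$. We abbreviate $\Mon(M,\varphi)$ to $\Mon$.

The Thom classes $a_S$ of the exceptional sets over the twelve singular tori $S$ form a basis of $H^2(M;\Q)$. A basis of $V=H^3(M;\Q)$ is given by
\[
u_g=\pm dx_{\ell_g}\quad(1\ne g\in\Gamma),\qquad u_{S,i}=dx_i\wedge a_S\quad(S\text{ of type }\rho,\ i\in\ell_\rho),
\]
where the signs are those in $\varphi_0$. We have $a_Sa_{S'}=0$ for $S\ne S'$. If $S$ has type $\rho$, then $a_S^2$ pairs negatively with $u_\rho$ and trivially with all other basis vectors. Hence
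\[
W=\{u\in V\,:\,u\cup H^2\cup H^2=0\}
\]
is spanned by the $40$ basis vectors other than $u_\alpha,u_\beta,u_\gamma$. The cone $\mathcal C$ consists of the classes in which these three vectors have positive coefficients.

\begin{lemma}\label{flat}
For each $S$, the group $\Mon$ contains an element $s_S$ that changes the signs of the three classes $u_{S,i}$ and fixes the other basis vectors of $V$. If $S$ and $S'$ have the same type, it contains an element that maps each $u_{S,i}$ to $\pm u_{S',i}$.
\end{lemma}

\begin{proof}
Keep the flat orbifold fixed and rotate $\lambda|_S$ to its negative. The resolution returns to itself with the exceptional spheres over $S$ reoriented, which gives $s_S$. The translations of $T^7$ of order two commute with $\Gamma$, preserve $\varphi_0$, and act transitively on the tori of each type. The construction in Proposition \ref{loops} turns them into the remaining elements.
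\end{proof}

Next we show that resolving in two stages leads to the same component. Let $O'$ be obtained from $T^7/\Gamma$ by resolving some of the singular tori, and let $(\varphi'_t,\psi'_t)$ be a Kummer pair on it. This pair is flat on a fixed tubular neighbourhood $U$ of the remaining singular set $L'$.

\begin{lemma}\label{stages}
Let $\tilde\varphi_t$, $0<t\le t_0$, be a continuous family of torsion-free structures on $O'$. Suppose that $\chi_t=\tilde\varphi_t-\varphi_t'$ satisfies, for all $n\ge0$,
\begin{equation}\label{close}
\|\chi_t\|_{L^2}=O(t^4),\qquad |\nabla^n\chi_t|=O(t^{1/2-n})\text{ on }O',\qquad |\nabla^n\chi_t|=O(t^4)\text{ on }U .
\end{equation}
Then, for small $t$, the orbifold $(O',\tilde\varphi_t)$ is resolvable and determines $\cM(M)_\varphi$.
\end{lemma}

\begin{proof}
Resolvability follows from the last estimate. Fix a class in $H^1(L';\R)$ that is non-zero on each torus, and always take $\lambda$ to be its harmonic representative. Put $\tilde\varphi_0=\varphi_0$ on $U$. The structures $c\tilde\varphi_r|_U$, where $r$ ranges over a small interval $[0,t_1]$ and $c$ is locally constant with values in $[\frac12,2]$, form a compact set of data.

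By Remark \ref{jkrem}, applying Theorem \ref{jk} to $(O',\tilde\varphi_t)$ at any scale $s\le t$ therefore gives a $K$-admissible pair, with $K$ independent of $s$ and $t$. Indeed, outside $U$ the error vanishes and the geometry is bounded at scale $t\ge s$. So, for small $t$, the component determined by $(O',\tilde\varphi_t)$ is the one obtained with $s=t$.

For $\theta\in[0,1]$, define on $O'$
\[
(\varphi^\theta,\psi^\theta)=(1-\theta)(\varphi'_t,\psi'_t)+\theta\bigl(\tilde\varphi_t,\Theta(\tilde\varphi_t)\bigr).
\]
By Taylor expansion, its error is $(1-\theta)(\Theta(\varphi_t')-\psi'_t)+Q$, where
\[
|Q|\le C|\chi_t|^2,\qquad |\nabla Q|\le C\bigl(|\chi_t||\nabla\chi_t|+|\chi_t|^2|\nabla\varphi_t'|\bigr).
\]
The error is thus $O(t)$ in $C^0$ and $O(t^4)$ in $L^2$, and its derivative is bounded.

On $U$, apply Theorem \ref{jk} at scale $t$ to $c_\theta\tilde\varphi_{\theta t}$, where $c_\theta=1+O(t^4)$ is chosen so that this form has the same periods over $L'$ as $\varphi^\theta$. The pair $(c_\theta\tilde\varphi_{\theta t},\Theta(c_\theta\tilde\varphi_{\theta t}))$ differs from $(\varphi^\theta,\psi^\theta)|_U$ by exact forms, which have primitives of size $O(t^4)$ with all derivatives. Cutting off these primitives on a fixed annulus joins the two pairs with an error $O(t^4)$.

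We obtain a path of uniformly admissible pairs at scale $t$ on $M$. For $\theta=1$ it is the pair constructed from $(O',\tilde\varphi_t)$. For $\theta=0$ it is joined to a Kummer pair by Remark \ref{jkrem}(c). Theorem \ref{joyce} completes the proof.
\end{proof}

\section{Algebraic Models for Partial Resolutions}\label{S3}

Fix an ordering $(\rho,\sigma,\tau)$ and write
\[
T^7=S^1\times A\times E_\sigma\times E_\rho,
\]
where the factors have the coordinates indexed by $\{k\}$, $\ell_{\sigma\rho}\setminus\{k\}$, $\ell_\sigma\setminus\{k\}$ and $\ell_\rho\setminus\{k\}=\{j,e\}$. The decomposition $\varphi_0=dx_k\wedge\omega+\operatorname{Re}\Omega$ turns the last three factors into elliptic curves. The involution $\sigma$ is a point reflection on $A\times E_\rho$, the involution $\rho$ is a point reflection on $A\times E_\sigma$, and $\sigma\rho$ acts on $A$ by a non-zero translation. The involution $\tau$ reflects $S^1$ and is antiholomorphic, with fixed points, on each of the three curves.

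We therefore have $A/\langle\sigma,\rho\rangle=\PP^1$, and $A=\{s_\sigma^2=q_\sigma(z),\ s_\rho^2=q_\rho(z)\}$ for two quadratic forms with four distinct roots in total. Let $f_\sigma$ and $f_\rho$ be quartic forms defining the branch points of $E_\rho\to E_\rho/\sigma=\PP^1$ and $E_\sigma\to E_\sigma/\rho=\PP^1$, respectively. For forms $F,F_\sigma,F_\rho$ of bidegree $(2,4)$ on $\PP^1\times\PP^1$, put
\[
R(F)=\{y^2=F(z,\zeta)\},\qquad Y(F_\sigma,F_\rho)=R(F_\sigma)\times_{\PP^1}R(F_\rho),
\]
where the fibre product is taken over the coordinate $z$. If $R(F)$ is smooth, it is a rational elliptic surface. The fibre product of two such surfaces without a common critical value is a smooth Calabi--Yau threefold \cite{Schoen}. Taking invariants gives
\[
(A\times E_\sigma\times E_\rho)/\langle\sigma,\rho\rangle=Y(q_\sigma f_\sigma,q_\rho f_\rho),
\]
and the flat K\"ahler class is the pull-back of a K\"ahler class $\kappa$ on $(\PP^1)^3$.

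We choose coordinates in which $\tau$ is complex conjugation, all four forms are real, and the roots of $q_\sigma q_\rho$ are finite. Since $\Gamma/\langle\sigma\rangle$ acts freely and by translations on the fixed points of $\sigma$ in $A\times E_\rho$, the following holds, and likewise for $\rho$:
\begin{equation}\label{nonreal}
\text{no point with }q_\sigma=f_\sigma=0\text{ is real, and }f_\sigma\text{ has either four real roots or none.}
\end{equation}

Choose generic real forms $G_\sigma,G_\rho$ of bidegree $(2,4)$. For small $\varepsilon>0$ define
\[
Y_\varepsilon=Y(q_\sigma f_\sigma+\varepsilon G_\sigma,\ q_\rho f_\rho+\varepsilon G_\rho),\qquad
X_\varepsilon=\{s_\sigma^2=q_\sigma,\ y^2=q_\rho f_\rho+\varepsilon G_\rho\}.
\]
The K3 surface $X_\varepsilon$ is a smoothing of $(A\times E_\sigma)/\rho$, on which $\bar\Gamma=\Gamma/\langle\rho\rangle$ acts. By Yau's theorem, the class $\kappa$ gives torsion-free $\GTwo$-structures on the orbifolds
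\begin{equation}\label{partial}
(S^1\times Y_\varepsilon)/\tau\qquad\text{and}\qquad (S^1\times E_\rho\times X_\varepsilon)/\bar\Gamma .
\end{equation}

\begin{prop}\label{same}
For small $\varepsilon>0$, the orbifolds \eqref{partial} are diffeomorphic to the resolutions of $T^7/\Gamma$ along the tori of types $\sigma$ and $\rho$, and of type $\rho$, respectively. Both are resolvable and determine $\cM(M)_\varphi$.
\end{prop}

\begin{proof}
Put $\varepsilon=t^4$. We verify \eqref{close} for $Y_\varepsilon$. The argument for $X_\varepsilon$ is the same with one factor omitted.

\emph{Step 1: an approximate solution.}
Consider the singular curve of $Y_0$ over a node of $R(q_\sigma f_\sigma)$; the other singular curves are treated symmetrically. By the holomorphic Morse lemma with a parameter, the first factor of the fibre product is locally $\{c_1^2+c_2^2+c_3^2=\varepsilon\}$, where for $\varepsilon=0$ the $c_i$ are quadratic forms in the flat coordinates of $\C^2/\pm1$. A fixed multiple of $(|c|^2+\varepsilon)^{1/2}$ is the potential of an Eguchi--Hanson metric of size $t$ on this surface.

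The second factor is locally a smooth family of elliptic curves over the $(z,\varepsilon)$-plane, and it is holomorphically trivial for $\varepsilon=0$. Extend this trivialisation smoothly. It identifies a fixed neighbourhood in $Y_\varepsilon$ with a region in the product of the Eguchi--Hanson space and $E_\sigma$. The complex structures and holomorphic volume forms agree up to tensors whose $n$-th derivatives are $O(t^{4-n})$.

Away from the singular curves, choose any smooth trivialisation of the family $Y_\varepsilon$. On a fixed annulus, it differs by $O(\varepsilon)$ from the radial identification of the Eguchi--Hanson space with its cone, so the two can be patched. This gives the diffeomorphism with the partial resolution.

Write the flat K\"ahler form as $\kappa+\ddb v_0$, with a product representative of $\kappa$. Away from the singular curves, transport $v_0$ to $Y_\varepsilon$. Near the curve above, $v_0$ is the sum of the cone potential, a smooth function on the first factor, and a function on $E_\sigma$. Replace the cone potential by the Eguchi--Hanson potential and extend the other two terms by the same formulae. The two choices differ by $O(\varepsilon)$ on the annulus, and we patch them to a function $v_\varepsilon$. All choices can be made $\tau$-invariant by \eqref{nonreal}.

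Then $\omega=\kappa+\ddb v_\varepsilon$ is K\"ahler. With $\Omega$ normalised to have the same total volume, $dx_k\wedge\omega+\operatorname{Re}\Omega$ differs from the Kummer structure by a form whose $n$-th derivatives are $O(t^{4-n})$.

\emph{Step 2: the Ricci-flat metric.}
This metric is $\omega+\chi$, where $\chi$ is $\partial\bar\partial$-exact and solves
\[
\tr_\omega\chi=h+Q(\chi).
\]
Here $|\nabla^nh|=O(t^{4-n})$, and $Q$ consists of the quadratic and cubic terms of the Monge--Amp\`ere equation. Consider the norm
\[
\|\chi\|_n=t^{-7/2}\|\chi\|_{L^2}+\|\chi\|_{C_t^{n,1/2}},
\]
where the subscript $t$ means that each derivative is weighted by $t$. It is submultiplicative up to a uniform constant.

Let $P$ send a function $f$ to the $\partial\bar\partial$-exact form whose trace is $f$ minus its mean. By Stokes' theorem, $P$ is uniformly bounded on $L^2$. The K\"ahler identities express $(d+d^*)Pf$ as a constant multiple of $d^cf$. Schauder estimates on balls of radius comparable to $t$ now show that $P$ is uniformly bounded for $\|\cdot\|_n$. As $\|h\|_n=O(t^{1/2})$, the map $\chi\mapsto P(h+Q(\chi))$ has a fixed point of norm $O(t^{1/2})$. It solves the equation up to an additive constant, which vanishes by integration. Uniqueness of the Ricci-flat metric gives the first two estimates in \eqref{close}.

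On a fixed neighbourhood of the real locus, the geometry is bounded, and interpolation gives $\|\chi\|_{C^{1/4}}=O(t^{1/4})$. There $\chi$ solves a linear elliptic system with coefficients uniformly close in $C^{1/4}$ to those of $d+d^*$. Interior estimates bound all its derivatives in terms of $\|\chi\|_{L^2}$ and the derivatives of $h$, which are $O(t^4)$. This is the third estimate, and Lemma \ref{stages} applies.
\end{proof}

To keep the orbifolds resolvable along longer paths, we need continuity of Ricci-flat metrics under degeneration. For one-parameter smoothings this goes back to Ruan and Zhang \cite{RZ}. We need several parameters, and for double covers the proof is short.

\begin{lemma}\label{converge}
Let $(Z_b,\kappa_b)$ be a smooth family of closed K\"ahler threefolds. Let $L_i$ be one or two line bundles on this family whose product is the anticanonical bundle, and let $F_{i,b}$ be holomorphic sections of $L_i^2$ depending smoothly on $b$. Put $Y_b=\{y_i^2=F_{i,b}\}$ and $F_b=\prod_iF_{i,b}$. Suppose that $\{F_0=0\}$ is reduced with normal crossings, and that $Y_0$ has a Ricci-flat orbifold K\"ahler form $\omega_0$ in the class $\kappa_0$.

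As $b\to0$ through parameters for which $Y_b$ is smooth, the Ricci-flat forms $\omega_b\in[\kappa_b]$ converge to $\omega_0$, smoothly on compact subsets of the regular part of $Y_0$.
\end{lemma}

\begin{proof}
Write $\omega_b=\kappa_b+\ddb v_b$ with $\sup v_b=0$. By uniqueness, $v_b$ is invariant under the deck group. It descends to a continuous $\kappa_b$-plurisubharmonic function on $Z_b$ with
\[
(\kappa_b+\ddb v_b)^3=c_b|F_b|^{-1}\kappa_b^3 .
\]
The function $|F_0|^{-p}$ is integrable for $p<2$. By the semicontinuity theorem of Demailly and Koll\'ar \cite[Theorem 0.2]{DK}, applied in charts, $|F_b|^{-p}\to|F_0|^{-p}$ in $L^1$ for these $p$. Ko\l odziej's estimate bounds $\|v_b\|_{L^\infty}$ in terms of the $L^{3/2}$-norm of the density and the constants in Skoda's integrability theorem, see \cite[Theorem A]{DGG}. The latter are locally uniform in a smooth family. Hence the $v_b$ are uniformly bounded.

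For a small fixed $\mu>0$, the form $\nu_b=\kappa_b+\mu\,\ddb\sum|y_i|^2$ is K\"ahler, with uniformly bounded curvature, on a disc bundle containing $Y_b$. The Chern--Lu inequality for the inclusion of $Y_b$ reads
\[
\Delta_{\omega_b}\log\tr_{\omega_b}\nu_b\ge-C\tr_{\omega_b}\nu_b .
\]
As $\omega_b-\nu_b$ has a uniformly bounded potential, the maximum principle gives $\omega_b\ge\nu_b/C'$. On compact subsets of the regular part, the Monge--Amp\`ere equation then gives an upper bound for $\omega_b$, and the Evans--Krylov and Schauder estimates bound all derivatives.

Every subsequential limit of the $v_b$ is a bounded solution of the equation for $b=0$ outside an analytic subset of $Z_0$, and so extends to a bounded solution on $Z_0$. Such solutions are unique up to constants \cite{Kol}.
\end{proof}

\section{Monodromy of Orbifold Resolutions}\label{S4}

Let $\cN$ be the set of nilpotent endomorphisms $N$ of $V$ such that $\exp(nN)$ is induced by an element of $\Mon$ for some integer $n\ge1$. For basis vectors $u,u',u''$, we write $[u\to u'\to u'']$ for an endomorphism that maps $u$ to a non-zero multiple of $u'$, maps $u'$ to a non-zero multiple of $u''$, and kills all other basis vectors. The notation $[u\to u']$ is analogous.

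\subsection{Families of K3 surfaces}

Let $X=X_\varepsilon$, identified with the Kummer resolution of $T^4/\rho$, where $T^4=A\times E_\sigma$. The group $\bar\Gamma\cong\Z_2^2$ gives an orthogonal decomposition
\[
H^2(X;\Q)=H_0\oplus\bigoplus_{i\in\ell_\rho}H_i,
\]
where $H_0$ is the invariant part and $\bar\Gamma$ acts on $H_i$ as it does on $dx_i$.

Fix $i\in\ell_\rho$, and let $g$ and $h=g\rho$ be the two other elements of $\Gamma\setminus\{1\}$ that fix $dx_i$. Then $H_i$ has a basis $\eta_g,\eta_h,\eta_S$, with $S$ of type $\rho$, such that
\[
u_g=dx_i\wedge\eta_g,\qquad u_h=dx_i\wedge\eta_h,\qquad u_{S,i}=dx_i\wedge\eta_S .
\]
The only non-zero products are $\eta_g\cdot\eta_h=\frac12$ and $\eta_S^2<0$. The classes $w_i=\eta_g+\eta_h$ are the periods of the flat hyperk\"ahler triple. As usual, a \emph{root} is an integral class of square $-2$.

\begin{lemma}\label{roots}
Let $\delta\in H_0\oplus H_i$ be a root, and put $m=2\delta\cdot\eta_h$ and $m'=2\delta\cdot\eta_g$. Then $mm'\ge0$ and $(m,m')\ne(0,0)$. If $h$ translates along an index other than $i$, then $m\neq0$.
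\end{lemma}

\begin{proof}
The sixteen fixed points $p\in T^4$ form an affine space over $\mathbb F_2$. Let $n_p\in\Z$ be the value of $\delta$ on the exceptional sphere over $p$. The integers $m$ and $m'$ are the values of $\delta$ on generic coordinate tori in the directions $\ell_g\setminus\{i\}$ and $\ell_h\setminus\{i\}$, and $\delta$ vanishes on the other four coordinate tori. We have
\[
-2=\delta^2=mm'-\tfrac12\sum_p n_p^2 .
\]
A coordinate torus $T$ through four fixed points descends to a sphere in $X$. Twice this sphere is homologous to a generic parallel torus plus the four exceptional spheres, suitably oriented. Hence $\sum_{p\in T}n_p$ is congruent modulo $2$ to $m$, $m'$ or $0$, according to the direction of $T$.

If $mm'<0$, then $mm'\in\{-1,-2\}$ and $\sum n_p^2\le2$. But one of $m,m'$ is then odd, so each of four disjoint tori contains a point with $n_p$ odd. This is a contradiction.

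Suppose that $mm'=0$, so that $\sum n_p^2=4$. The element $h$ fixes $\delta$ and acts on the fixed points by a translation $s\ne0$. Therefore $n_p=\pm1$ on an affine plane $\Pi=\{p,p+s,p',p'+s\}$, and $n_p=0$ elsewhere. By the congruences, the Pl\"ucker coordinates of $\Pi$ are $m,m',0,0,0,0$ modulo $2$. In particular $(m,m')\ne(0,0)$. If $m=0$, then $\Pi$ is parallel to the coordinate plane $\ell_g\setminus\{i\}$. In that case $s$ has no component along $\ell_h\setminus\{i\}$.
\end{proof}

\begin{prop}\label{eichler}
If $h$ translates along an index other than $i$, then for every $S$ of type $\rho$ the set $\cN$ contains an element $[u_g\to u_{S,i}\to u_h]$.
\end{prop}

\begin{proof}
The endomorphism
\[
N(\xi)=(\xi\cdot\eta_h)\eta_S-(\xi\cdot\eta_S)\eta_h
\]
of $H^2(X;\Q)$ is skew and nilpotent. For a suitable $n\geq1$, the Eichler transformation $E=\exp(nN)$ is an isometry of the integral lattice. It commutes with $\bar\Gamma$, fixes $\eta_h$, and is the identity on the summands other than $H_i$.

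For $l\in\ell_\rho$, the space $H_l\otimes\R$ has signature $(1,5)$. From the sheet of $\{w^2=w_l^2\}$ through $w_l$, remove the hyperplanes orthogonal to the roots in $H_0\oplus H_l$. By Lemma \ref{roots}, none of them contains $w_l$. Let $K_l$ be the convex chamber containing $w_l$. The same lemma shows that $K_i$ is defined by the inequalities
\[
(\delta\cdot w)(\delta\cdot\eta_h)>0\qquad\text{for all roots }\delta\in H_0\oplus H_i .
\]
So $E$ preserves $K=\prod_lK_l$.

Let $K^\circ\subseteq K$ be the set of triples that are not orthogonal to any root. A root orthogonal to a point of $K$ has non-zero components in at least two of the three spaces $H_l$. Thus $K\setminus K^\circ$ is a locally finite union of submanifolds of codimension at least two, and $K^\circ$ is connected. For small $\varepsilon$, the period triple $w$ of $X_\varepsilon$ lies in $K^\circ$. Join $w$ to $Ew$ inside $K^\circ$.

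We now use the Torelli theorem for hyperk\"ahler K3 surfaces \cite[Section 7.3]{JoyceBook}. It states that every orthogonal triple of classes of equal positive square that is not orthogonal to a root is the period of a marked hyperk\"ahler K3 surface, which is unique up to a unique isomorphism and depends smoothly on the triple. Our path thus lifts to a path of hyperk\"ahler triples on $X$. By uniqueness, the action of $\bar\Gamma$ on cohomology lifts to a smooth family of isometric actions, and after an isotopy this family is constant. Again by uniqueness, the end points are related by a $\bar\Gamma$-equivariant diffeomorphism inducing $E$.

The resulting orbifolds $(T^3\times X)/\bar\Gamma$ are resolvable, because each component of a fixed set in $T^3\times X$ is the Riemannian product of a circle and a two-torus. Propositions \ref{loops} and \ref{same} give an element $F\in\Mon$ that preserves the splitting \eqref{split} of this orbifold and acts as $E$ on $\bigoplus_ldx_l\wedge H_l$.

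The element $s_S$ of Lemma \ref{flat} conjugates $N$ to $-N$ and is the identity on the second summand of \eqref{split}. Hence $Fs_SF^{-1}s_S^{-1}$ acts as $\exp(2nN)$ on the first summand and trivially on the second.
\end{proof}

By Table \eqref{table}, we obtain the following elements of $\cN$ for $S$ of type $\rho$:
\begin{equation}\label{ABC}
\begin{aligned}
A_S&=[u_{\sigma\tau}\to u_{S,e}\to u_{\abc}],\\
B_S&=[u_{\abc}\to u_{S,e}\to u_{\sigma\tau}]&&\text{if }\rho\ne\gamma,\\
C_{S,\tau}&=[u_\tau\to u_{S,j}\to u_{\rho\tau}]&&\text{for both choices of }\tau .
\end{aligned}
\end{equation}
None of them maps a class in $W$ to a class with a non-zero coefficient of $u_{S,j}$. The next subsection supplies monodromy that does.

\subsection{Families of real Calabi--Yau threefolds}

Fix a root $z_0$ of $q_\sigma$. We first move a non-real critical point of the second factor of $Y_\varepsilon$ until it lies over $z_0$.

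\begin{lemma}\label{family}
There is a smooth family of real rational elliptic surfaces $\pi_b\colon R_b\to\PP^1$ with the following properties. Its base $B$ consists of a small closed disc around $z_0$, with parameter $w$, and an arc attached to it at a point $w_0\ne z_0$.
\begin{itemize}
\item[(a)] The arc starts at $R(q_\rho f_\rho+\varepsilon G_\rho)$.
\item[(b)] The map $\pi_w$ has a non-real, non-degenerate critical point $p(w)$ with critical value $w$, which depends continuously on $w$.
\item[(c)] The only critical points in the family that lie over a root of $q_\sigma$ are $p(z_0)$ and its conjugate.
\end{itemize}
\end{lemma}

\begin{proof}
Write $q=q_\rho$ and $f=f_\rho$. Let $\mathcal F$ be the set of real forms $F$ of bidegree $(2,4)$ such that the curve $\{F=0\}$ is smooth and transverse to the two lines $\{q_\sigma=0\}$. Let $\mathcal F'\supseteq\mathcal F$ be the open set in which this is required at real points only.

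The semi-algebraic set $\mathcal F'\setminus\mathcal F$ has codimension at least two, by the following count. A singular point $(z,\zeta)$ with $\zeta$ non-real imposes six real linear conditions and moves in at most four parameters. One with $\zeta$ real and $z$ non-real imposes five conditions and moves in three. A tangency means that a complex quartic has a double root, or that a real quartic has a non-real double root. Both have codimension two.

By \eqref{nonreal} we have $qf\in\mathcal F'$. It therefore suffices to construct the family over the disc in such a way that $R_{w_0}=R(F)$, where $F$ lies in the component of $qf$ in $\mathcal F'$. By \eqref{nonreal} there are two cases.

\emph{Case 1: $f$ has no real roots.}
We may assume $f>0$. The segment from $qf$ to $q(\zeta^2+1)^2$ lies in $\mathcal F'$. Add to its end point a small real form, generic subject to the condition that its restriction to $z=z_0$ has a double root at $\zeta=\mathrm i$. Call the result $F_{z_0}$.

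The base points of this linear system are $(z_0,\mathrm i)$ and its conjugate, and the $z$-derivative of a generic member does not vanish there. By Bertini's theorem, $R(F_{z_0})$ is smooth. By genericity, these two points give the only critical points over the roots of $q_\sigma$, and they are non-degenerate. The map $F\mapsto F(z_0,\mathrm i)$ from real forms to $\C$ is onto. So the critical value is a submersion in $F$, and we obtain the family $F_w$.

\emph{Case 2: $f$ has four real roots.}
Then $q$ has no real roots, and we may assume $q>0$. Move together the two end points of an interval on which $f>0$. This gives a quartic $f_*$ with two simple real roots and a double root $\zeta_0$, near which $f_*\le0$. Choose a small generic real quartic $f_1$ with $f_1(\zeta_0)>0$, and put
\[
F_w=q(z)f_*(\zeta)+(z-w)(z-\bar w)f_1(\zeta).
\]
If $w$ is non-real and lies in a fixed large disc, then $F_w(z,\cdot)$ has four simple real roots for every real $z$, so $F_w\in\mathcal F'$. Moving $w$ to a root of $q$, and then moving the quartic factor to $f$, connects $F_w$ to $qf$ in $\mathcal F'$.

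If $z_0$ is non-real, then $R(F_{z_0})$ is smooth by Bertini's theorem and a direct check at the base points. We take $p(w)$ to be the point over $(w,\zeta_0)$.

If $z_0$ is real, the same argument applies away from $(z_0,\zeta_0)$. Near this point, the signs of $f_*$ and $f_1$ allow us to write the equation as
\[
UU'=(z-w)(z-\bar w),
\]
in coordinates where the real structure is $(U,U',z)\mapsto(\bar U',\bar U,\bar z)$. We replace the family by its small resolution $[U:z-w]=[z-\bar w:U']\in\PP^1$. This changes nothing for non-real $w$. In the two standard charts, the projection is $z=w+rU$ and $z=\bar w+r'U'$, and the real structure interchanges the charts. The origin of the first chart is the required point $p(w)$, and we choose $w_0$ non-real.

In both situations, (c) holds over the disc for generic $f_1$.
\end{proof}

\begin{prop}\label{conifold}
Let $I\subseteq W$ be a $\Mon$-invariant subspace that contains $dx_e\wedge H_e$, that is, the classes $u_{\sigma\tau}$, $u_{\abc}$ and $u_{S,e}$ for $S$ of type $\rho$. Then $I$ contains $u_{S,j}$ for all $S$ of type $\rho$.
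\end{prop}

\begin{proof}
\emph{Step 1: a family of resolvable orbifolds.}
Choose $\tau$-anti-invariant K\"ahler forms on the surfaces $R_b$, continuously in $b$ and starting in the class given by $\kappa$. This is possible by averaging and a partition of unity on $B$. For $\varepsilon'\ge0$ put
\[
R'_{\varepsilon'}=R(q_\sigma f_\sigma+\varepsilon'G_\sigma),\qquad Y_{b,\varepsilon'}=R'_{\varepsilon'}\times_{\PP^1}R_b .
\]
This is a double cover of $R_b\times\PP^1$, from which we pull back the K\"ahler class.

For $\varepsilon'=0$, the branch divisor is reduced with normal crossings, and $Y_{b,0}=(X_b\times E_\rho)/\sigma$. Here $X_b\to R_b$ is the double cover branched over $\{q_\sigma=0\}$, a K3 surface with at most two nodes. The Ricci-flat orbifold metric of $Y_{b,0}$ is the quotient of a product metric. By \eqref{nonreal} and Lemma \ref{family}, no singular point of $Y_{b,0}$ is real. The real locus therefore consists of three-tori, as it does at the flat point, and each is covered by a Riemannian product of a two-torus and a circle.

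By Lemma \ref{converge} and compactness of $B$, for all small $\varepsilon'>0$ the orbifold $(S^1\times Y_{b,\varepsilon'})/\tau$ is resolvable whenever $Y_{b,\varepsilon'}$ is smooth. At the start of the arc, this holds for the whole range $0<\varepsilon'\le\varepsilon$ if $\varepsilon$ was chosen small. This follows from Lemma \ref{converge} applied to $Z=(\PP^1)^3$ at the flat orbifold. So, for small $\varepsilon'$, the threefold $Y=Y_{w_0,\varepsilon'}$ is joined to $Y_\varepsilon$ through resolvable orbifolds. We use this path to identify their cohomology groups, and to identify $X_{w_0}$ with $X$.

\emph{Step 2: the loop.}
Choose discs $D$ and $D'$ around $z_0$ and the other root of $q_\sigma$. We take them so small that they contain no critical value of $\pi_b$ for $b$ on the arc, and none except $w$ and $\bar w$ for $b=w$. For small $\varepsilon'$, the surface $R'_{\varepsilon'}$ has six nodal fibres over each disc and no other singular fibres. Outside the discs it is identified with $R'_0$, so $Y$ is identified there with $(X\times E_\rho)/\sigma$.

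The monodromy of $R'_{\varepsilon'}$ around $\partial D$ is $-1$, which is not unipotent. So the six vanishing cycles are not all parallel. We can therefore choose an arc from $w_0$ to a critical value $z_1\in D$ of $R'_{\varepsilon'}$, entering $D$ once, whose vanishing cycle $c\in H_1(E_\rho)$ satisfies
\[
c_e:=\int_cdx_e\ne0 .
\]
Let $w$ run along this arc, circle $z_1$, and return.

At $w=z_1$, the threefold has exactly two ordinary double points, which are conjugate. They are distinct because $p(w)$ is not real, and their smoothing parameters are $w-z_1$ and $\bar w-\bar z_1$. Let $\Delta\subset Y$ be the vanishing sphere of the first one. The monodromy of the loop is the Dehn twist about $\Delta$ composed with its $\tau$-conjugate. By the Picard--Lefschetz formula, it acts on $\tau$-invariant classes $u\in H^3(Y;\Q)$ by
\begin{equation}\label{PL}
u\longmapsto u\pm\langle u,\Delta\rangle\,v,\qquad v=\mathrm{PD}(\Delta)+\tau^*\mathrm{PD}(\Delta).
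\end{equation}
By Propositions \ref{loops} and \ref{same}, this map is the restriction of an element of $\Mon$.

\emph{Step 3: the vanishing class.}
The sphere $\Delta$ is swept out, over the chosen arc, by the products of the vanishing cycles of the two factors. Take the Lefschetz thimble of $p(w_0)$ along an arc to $z_0$ that agrees with the chosen one outside $D$. Its preimage in $X$ is a vanishing sphere. Let $\delta$ be its class, so that $\delta^2=-2$ and $\sigma^*\delta=-\delta$.

The $\sigma$-anti-invariant part of $H^2(X;\Q)$ is $H_j\oplus H_e$. Thus $\delta=\delta_j+\delta_e$ and $\tau^*\delta=\delta_j-\delta_e$. The sphere lies over a small neighbourhood of a non-real point, so it is disjoint from its conjugate. Hence $\delta\cdot\tau^*\delta=0$, which gives
\[
\delta_j^2=\delta_e^2=-1 .
\]

A class $\xi\in H_j\oplus H_e$ restricts trivially to the fixed curves of $\sigma$. It therefore has an anti-invariant representative that vanishes over $D\cup D'$. Integrating over the fibres of $\Delta$, and using that the two sheets of $X\to R_{w_0}$ contribute equally to $\xi\cdot\delta$, we find
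\begin{equation}\label{pairing}
\langle dx_e\wedge\xi,\Delta\rangle=\pm\tfrac12c_e\,(\xi\cdot\delta).
\end{equation}
For $\xi=\delta_e$ this is non-zero. Since $dx_e\wedge\delta_e\in I$, equation \eqref{PL} gives $v\in I$.

As $v$ is $\tau$-invariant, we can write $v=dx_j\wedge\xi_j+dx_e\wedge\xi_e+v'$, where $\xi_j\in H_j$, $\xi_e\in H_e$, and $v'$ is a combination of classes $u_{S',i}$ with $S'$ of type $\sigma$. The class $v'$ is supported over $D\cup D'$.

For $\xi\in H_j$, the class $dx_e\wedge\xi$ is $\tau$-anti-invariant, and $\tau$ reverses the orientation of $Y$. Its cup product with $v$ is therefore twice \eqref{pairing}, up to sign. On the other hand, only the first term of $v$ contributes to this product, and it contributes a fixed non-zero multiple of $\xi\cdot\xi_j$. It follows that $\xi_j$ is a non-zero multiple of $\delta_j$.

Since $v\in W$, the coefficient of $\eta_\tau$ in $\xi_j$ vanishes. As $\xi_j^2\ne0$ and $\eta_{\rho\tau}$ is isotropic, the coefficient of $u_{S,j}$ in $v$ is non-zero for some $S$ of type $\rho$. The class $v-s_Sv\in I$ is then a combination of $u_{S,j}$ and $u_{S,e}$ in which $u_{S,j}$ occurs. Hence $u_{S,j}\in I$, and Lemma \ref{flat} gives the same for the other tori of type $\rho$.
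\end{proof}

\subsection{Generating an arithmetic group}

Let $\mathbf P\subset\SL(V)$ be the algebraic group of elements that preserve $W$ and act trivially on $V/W$. It is isomorphic to $\SL_{40}\ltimes\Hom(\Q^3,\Q^{40})$. Theorem \ref{A} follows from the next statement.

\begin{theorem}\label{precise}
The group $\Aut(H^*(M;\Z))$ acts on $V$ with finite kernel. Its image and the image of $\Mon$ are both commensurable with $\mathbf P(\Z)$.
\end{theorem}

\begin{proof}
\emph{Step 1: the upper bound.}
The cup product identifies $V/W$ with a space of quadratic forms on $H^2(M;\Q)$. The forms of rank four are the non-zero multiples of $u_\alpha$, $u_\beta$ and $u_\gamma$. Ring automorphisms thus permute these three lines, and they preserve a lattice in $V/W$. So a subgroup of finite index fixes $V/W$ and $H^7$ and has determinant one on $V$. It maps into $\mathbf P(\Z)$.

An element of this subgroup preserves the definite form $u_\alpha+u_\beta+u_\gamma$ on $H^2$, which leaves finitely many possibilities for its action there. By Poincar\'e duality, the kernel of the action on $V$ is finite.

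\emph{Step 2: the orbit of $u_{\abc}$ spans $W$.}
Let $I\subseteq W$ be the span of the $\Mon$-orbit of $u_{\abc}$. It is preserved by every element of $\cN$.

The elements $B_S$ of \eqref{ABC} show that $I$ satisfies the hypothesis of Proposition \ref{conifold} for $\rho=\alpha$ and $\rho=\beta$. Using both choices of $\tau$, we see that $I$ contains $u_{\beta\gamma}$, $u_{\alpha\gamma}$, and all $u_{S,i}$ with $S$ of type $\alpha$ or $\beta$.

Applying $C_{S,\beta}$ with $S$ of type $\alpha$ gives $u_{\alpha\beta}\in I$. Applying $A_S$ with $S$ of type $\gamma$ then gives $u_{S,2}\in I$. Now Proposition \ref{conifold} applies to $\rho=\gamma$ as well, and $I=W$.

\emph{Step 3: transvections in the direction of $u_{\abc}$.}
If some elements of $\cN$ are strictly triangular in a common basis, then the rational Lie algebra they generate lies in $\cN$. Indeed, suitable powers of their exponentials generate a lattice in the corresponding unipotent group, and every rational point of that group has a power in the lattice. Each bracket below is of this kind.

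Let $S$ have type $\rho$. Choose $S'$ of a type $\rho'\in\{\alpha,\beta\}\setminus\{\rho\}$, and let $\{e'\}=\ell_{\rho'}\cap\ell_{\abc}$. From \eqref{ABC} we compute
\[
[B_{S'},A_S]=[u_{S,e}\to u_{S',e'}],\qquad \bigl[A_{S'},[B_{S'},A_S]\bigr]=[u_{S,e}\to u_{\abc}].
\]
The bracket of the last element with $A_S$ is $[u_{\sigma\tau}\to u_{\abc}]$. As $\rho$ was arbitrary, $[u_{\rho\tau}\to u_{\abc}]$ lies in $\cN$ too. Bracketing it once and twice with $C_{S,\tau}$ gives $[u_{S,j}\to u_{\abc}]$ and $[u_\tau\to u_{\abc}]$.

We have now obtained $[u\to u_{\abc}]$ for every basis vector $u\ne u_{\abc}$. Taking linear combinations, we get
\begin{equation}\label{row}
u_{\abc}\otimes\mu\in\cN\qquad\text{for all }\mu\in V^\vee\text{ with }\mu(u_{\abc})=0 .
\end{equation}

\emph{Step 4: conclusion.}
By conjugation, \eqref{row} holds for every vector in the orbit of $u_{\abc}$. By Step 2, this orbit contains a basis $v_1,\dots,v_{40}$ of $W$. Extend it to a basis of $V$. Then there is an $n\ge1$ such that the image of $\Mon$ contains all elementary matrices
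\begin{equation}\label{elementary}
1+n\,v_r\otimes v_s^\vee,\qquad 1\le r\le40,\quad 1\le s\le43,\quad r\ne s .
\end{equation}
Those with $s\le40$ generate a subgroup of finite index in $\SL_{40}(\Z)$, by a theorem of Tits \cite{Tits}. Those with $s>40$ generate a lattice in $\Hom(\Q^3,\Q^{40})$. Together they generate a group commensurable with $\mathbf P(\Z)$.
\end{proof}

\section{Applications to $\GTwo$-Moduli Spaces}\label{S5}

Theorem \ref{B} rests on the following criterion, which is not specific to Joyce's example.

\begin{prop}\label{criterion}
Let $(M,\varphi)$ be any closed, simply connected $\GTwo$-manifold. If $\Mon(M,\varphi)$ contains a virtually polycyclic subgroup of Hirsch length greater than $b^3(M)$, then $H_*(\cM(M)_\varphi;\Q)$ is infinite-dimensional.
\end{prop}

\begin{proof}
Write $\cM=\cM(M)_\varphi$. The group $\Diff(M)$ acts properly on the space of Riemannian metrics \cite{Ebin}. Hence $\Mod(M,\varphi)$ acts properly discontinuously on $\cM$.

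By Sullivan \cite[Theorems 6.1, 10.3 and 13.3]{Sullivan}, the group of mapping classes acting trivially on cohomology is finitely generated nilpotent, up to passing to subgroups of finite index and dividing by finite normal subgroups. In particular, it is virtually polycyclic. The preimage of the given subgroup in $\Mod(M,\varphi)$ is thus virtually polycyclic as well.

Choose a torsion-free subgroup $\Pi$ of finite index in this preimage that is an orientable Poincar\'e duality group. Its dimension $d$ is its Hirsch length, so $d>b^3(M)$. It acts freely on $\cM$, and $\cM/\Pi$ is a manifold of dimension $b^3(M)$.

Suppose that $H_*(\cM;\Q)$ is finite-dimensional, and let $H=H_m(\cM;\Q)$ be the top non-zero group. Consider the spectral sequence of the covering with coefficients in the dual module $H^\vee$,
\[
E^2_{p,q}=H_p\bigl(\Pi;H_q(\cM;\Q)\otimes H^\vee\bigr)\Longrightarrow H_{p+q}(\cM/\Pi;H^\vee).
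\]
It vanishes for $p>d$ and for $q>m$, so the corner term $E^2_{d,m}$ survives. By Poincar\'e duality, this term is $(H\otimes H^\vee)^\Pi$. Since $H$ is finite-dimensional, it contains the identity of $H$. Thus $\cM/\Pi$ has non-zero homology in degree $d+m>b^3(M)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Choose a subspace $W_1\subset W$ of dimension $21$. The group $1+\Hom(V/W_1,W_1)$ is an abelian subgroup of $\mathbf P$ of dimension $21\cdot22=462$. By Theorem \ref{precise}, $\Mon$ contains a virtually polycyclic subgroup of Hirsch length $462>43$, and Proposition \ref{criterion} applies.

Suppose that the fundamental group were finite and all higher homotopy groups had finite rank. By Serre's theorem, the universal cover would have finite-dimensional rational homology in each degree. The same would then hold for the $43$-manifold $\cM(M)_\varphi$, a contradiction.
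\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $u\in\mathcal C$. Rescaling the seven monomials of $\varphi_0$ by positive constants gives a connected family of flat resolvable orbifolds. Their resolutions realise arbitrary positive coefficients of $u_\alpha,u_\beta,u_\gamma$, since these are periods over tori away from the gluing region. The period image of $\cM(M)_\varphi$ is open, so it meets the affine space $u+W_\R$ in a non-empty open set. It is also $\Mon$-invariant. It thus suffices to show that the orbit of $u$ under the matrices \eqref{elementary} is dense in $u+W_\R$.

Let $y_1,\dots,y_{43}$ be the coordinates of $u$, scaled and ordered so that $y_{43}=1$. By assumption, some $y_s$ is irrational. The matrices \eqref{elementary} allow us to change each $y_r$ with $r\le40$ and $r\ne s$, independently, by any element of the dense subgroup $n(\Z+\Z y_s)\subset\R$. This proves density if $s>40$. If $s\le40$, we make these changes so that one of the new coordinates $y_r$ is irrational, and then use $y_r$ to adjust $y_s$ in the same way.
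\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The cone dual to $\mathcal C$ is generated by the classes of the singular tori. So the statement about $H_3$ follows from Corollary \ref{C}.

Let $v\in H^3(M;\R)$ be Poincar\'e dual to $0\neq c\in H_4(M;\R)$. The map $\varphi'\mapsto[\Theta(\varphi')]$ is a local diffeomorphism \cite[Section 10.4]{JoyceBook}. We may therefore assume that $\psi=[\Theta(\varphi)]$ does not annihilate $W$. Choose $w\in W$, not proportional to $v$, with $\psi\cup w\ne0$. Choose $\mu\in V^\vee$ with $\mu(w)=0$ and $\mu(v)\ne0$.

By Theorem \ref{precise}, the transvection $1+n\,w\otimes\mu$ is induced by some $f\in\Mod(M,\varphi)$ for every sufficiently divisible integer $n$. For a suitable such $n$, the product
\[
\psi\cup f^*v=\psi\cup v+n\mu(v)\,\psi\cup w
\]
is negative. Then $\varphi'=(f^{-1})^*\varphi$ has the required property.
\end{proof}

\begin{thebibliography}{99}

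\bibitem{Borcea} C.~Borcea, \emph{Diffeomorphisms of a K3 surface}, Math. Ann. \textbf{275} (1986).

\bibitem{BSN} A.~P.~Braun and S.~Sch\"afer-Nameki, \emph{Compact, singular $G_2$-holonomy manifolds and M/heterotic/F-theory duality}, arXiv:1708.07215.

\bibitem{CGH} D.~Crowley, S.~Goette and T.~Hertl, \emph{Path components of $\GTwo$-moduli spaces may be non-aspherical}, arXiv:2503.15829.

\bibitem{CGN} D.~Crowley, S.~Goette and J.~Nordstr\"om, \emph{An analytic invariant of $G_2$ manifolds}, Invent. Math. \textbf{239} (2025).

\bibitem{DK} J.-P.~Demailly and J.~Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001).

\bibitem{DGG} E.~Di Nezza, V.~Guedj and H.~Guenancia, \emph{Families of singular K\"ahler--Einstein metrics}, J. Eur. Math. Soc. \textbf{25} (2023), arXiv:2003.08178.

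\bibitem{Ebin} D.~G.~Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. \textbf{15}, Amer. Math. Soc., 1970.

\bibitem{Hertl} T.~Hertl, \emph{Fibrewise orbifold resolutions with applications to $\GTwo$-moduli spaces}, arXiv:2606.21128.

\bibitem{JoyceI} D.~D.~Joyce, \emph{Compact Riemannian 7-manifolds with holonomy $G_2$. I}, J. Differential Geom. \textbf{43} (1996).

\bibitem{JoyceBook} D.~D.~Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem{JK} D.~Joyce and S.~Karigiannis, \emph{A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi--Hanson spaces}, J. Differential Geom. \textbf{117} (2021), arXiv:1707.09325.

\bibitem{Kol} S.~Ko\l odziej, \emph{The Monge--Amp\`ere equation on compact K\"ahler manifolds}, Indiana Univ. Math. J. \textbf{52} (2003).

\bibitem{KN} A.~Kovalev and J.~Nordstr\"om, \emph{Asymptotically cylindrical 7-manifolds of holonomy $G_2$ with applications to compact irreducible $G_2$-manifolds}, Ann. Global Anal. Geom. \textbf{38} (2010).

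\bibitem{RZ} W.-D.~Ruan and Y.~Zhang, \emph{Convergence of Calabi--Yau manifolds}, Adv. Math. \textbf{228} (2011).

\bibitem{Schoen} C.~Schoen, \emph{On fiber products of rational elliptic surfaces with section}, Math. Z. \textbf{197} (1988).

\bibitem{Sullivan} D.~Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES \textbf{47} (1977).

\bibitem{Thakar} O.~Thakar, \emph{Entropy-minimizing diffeomorphisms on a $G_2$-manifold}, arXiv:2602.07204.

\bibitem{Tits} J.~Tits, \emph{Syst\`emes g\'en\'erateurs de groupes de congruence}, C. R. Acad. Sci. Paris S\'er. A \textbf{283} (1976).

\bibitem{Verbitsky} M.~Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math. \textbf{215} (2015).

\end{thebibliography}

\end{document}
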